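\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\kbar}{\overline{k}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\ann}{ann}
\DeclareMathOperator{\Frac}{Frac}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{On generating tuples of a polynomial algebra}
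\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Embedding Problem asks whether any $n$ generators of a polynomial
algebra in $d$ variables can be transformed, by an automorphism of affine
$n$-space, into the $d$ variables followed by zeros. Over an infinite field
the answer is known to be positive for $n\geq 2d+2$. We prove that it is
positive for $n\geq (3d+5\sqrt d)/2$. Up to a term of lower order, this is
the range of Haefliger's unknotting theorem for smooth spheres. We also settle
the case $n=2d+1$ for all $d\geq 2$. In particular, every plane in $\A^5$ is
rectifiable.
\end{abstract}

\maketitle

\section{Introduction}

All rings below are commutative with $1$, and $k$ is an infinite field of
any characteristic. Let $R$ be a $k$-algebra and let
$R[w]=R[w_1,\dots,w_d]$ be a polynomial algebra. We call
$f=(f_1,\dots,f_n)\in R[w]^n$ a \emph{generating tuple} if $R[f]=R[w]$,
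that is, if $f\colon\A^d_R\to\A^n_R$ is a closed embedding. Two tuples $f$
and $g$ are \emph{equivalent} if $g=\theta(f)$ for some $R$-automorphism
$\theta$ of $\A^n_R$. A tuple is \emph{rectifiable} if it is equivalent to
$(w_1,\dots,w_d,0,\dots,0)$.

First and Reichstein \cite{FR} carried Forster's bound on the number of
generators \cite{forster} over from modules to algebras. For projective
modules, Forster's existence theorem has a uniqueness counterpart: by Bass's
cancellation theorem \cite{bass}, any two sufficiently long generating tuples
differ by an invertible matrix. For algebras, uniqueness is hard already in
the free case. Whether a generating tuple of a polynomial algebra over $k$
must be rectifiable is the \emph{Embedding Problem}, one of the basic
questions of affine algebraic geometry; see \cite{kraft}. The following
general answer goes back to Craighero, Jelonek, Kaliman, Nori and Srinivas.

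\begin{thm}[\cite{craighero,jelonek,kaliman,srinivas}]\label{thm.classical}
If $n\geq 2d+2$, then every generating $n$-tuple of $k[w_1,\dots,w_d]$ is
rectifiable.
\end{thm}

Lines in the plane are rectifiable in characteristic $0$ \cite{AM,suzuki},
but not in positive characteristic \cite{nagata}. Shastri \cite{shastri}
found knotted, hence non-rectifiable, lines in $\A^3_{\mathbb R}$. To our
knowledge, the bound of Theorem~\ref{thm.classical} has not been lowered for
any $d\geq2$. For $n=2d+1$ and $k=\mathbb C$, Feller and Stampfli \cite{FS}
obtained rectifiability by a \emph{holomorphic} automorphism. For $n=2d+1$
and $k=\overline{\mathbb F}_p$, Das \cite{das} proved the weaker statement
that the image is a complete intersection. Our main result lowers the
coefficient of $d$ from $2$ to $3/2$.

\begin{thm}\label{thm.main}
Every generating $n$-tuple of $k[w_1,\dots,w_d]$ is rectifiable in each of
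the following cases:
\begin{enumerate}
\item[(a)] $n\geq 2d+1$ and $d\geq 2$;
\item[(b)] $n\geq\dfrac{3d+5\sqrt d}{2}$.
\end{enumerate}
\end{thm}

Some consequences are collected in Section~\ref{sect.applications}. We make
three remarks on the statement.

(i) Theorem~\ref{thm.classical} is an analogue of Whitney's unknotting
theorem. Haefliger proved that smooth knots $S^d\subset S^n$ are trivial when
$2n>3d+3$, and that this fails for $2n=3d+3$ \cite{haefliger1,haefliger2}.
Part (b) reaches Haefliger's range asymptotically. We do not know whether the
term $5\sqrt d$ can be replaced by a constant.

(ii) Shastri's examples show that (a) is false for $d=1$ and $k=\mathbb R$.

(iii) The rectifying automorphism is obtained by patching. We do not claim
that it is tame.

The proof treats the problem as a local one over a base ring, as in
\cite{FR}, even though the given base is a field. A redundant generator can
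be replaced by a variable, and this variable can then be absorbed into the
base ring. In the range of Theorem~\ref{thm.main} there need not be any
redundant generator. The main new step is to exchange one generator for a
variable $\varphi$, chosen so that $s$ further generators become redundant
where $\varphi\neq0$, and $s$ others where $\varphi\neq1$. Both $s$ and the
number of times we repeat this step have order $\sqrt d$. In the end about
half of the variables lie in the base ring. The classical projection argument
then applies locally, once the limits of secants at infinity are under
control.

Several tools are borrowed. Lemma~\ref{lem.patch} is the patching method of
Quillen \cite{quillen} and Bass--Connell--Wright \cite{BCW}.
Lemma~\ref{lem.secant} is the proof of Theorem~\ref{thm.classical}, carried
out over a local ring. Lemma~\ref{lem.family} is a variant of the
transversality theorem of \cite{AFKKZ}. Changing one coordinate along the
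double locus of the others is an idea familiar from the work of Gromov and
Eliashberg \cite{GE}.

\section{Preliminary Lemmas}\label{sect.prelim}

Rectifiability does not depend on the choice of variables or on the order of
the entries. We shall often use the following two rules.

\begin{enumerate}
\item[(R1)] If $f_i-g\in R[f_j: j\neq i]$, then replacing $f_i$ by $g$ gives
an equivalent tuple. In particular, if some entries are \emph{redundant},
meaning that the others already generate, then they may be replaced by
arbitrary elements.
\item[(R2)] Suppose $f=(\varphi,f')$, where
$\varphi=(\varphi_1,\dots,\varphi_j)$ is part of a system of variables
$(\varphi,w')$ of $R[w]$. Then $f'$ is a generating tuple of $R[\varphi][w']$
over $R[\varphi]$. If $f'$ is rectifiable over $R[\varphi]$, then $f$ is
rectifiable over $R$.
\end{enumerate}

A \emph{Laurent ring} is a $k$-algebra isomorphic to
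$k[t_1^{\pm1},\dots,t_a^{\pm1},t_{a+1},\dots,t_b]$ for some $0\le a\le b$. By
Swan's extension of the Quillen--Suslin theorem \cite{swan}, finitely
generated projective modules over a Laurent ring are free.

\begin{lem}\label{lem.patch}
Let $R$ be a Laurent ring and $f\in R[w]^N$ a generating tuple. If $f$ is
rectifiable over $R_\fm$ for every maximal ideal $\fm$, then $f$ is
rectifiable over $R$.
\end{lem}

\begin{proof}
After a translation, $f(0)=0$. Put $f^{(t)}=f(tw)/t\in R[t][w]^N$. Let $\fq$
be the set of all $c\in R$ for which $f^{(t)}$ and $f^{(t+cv)}$ are
equivalent over the polynomial ring $R[t,v]$. Substituting $rv$ for $v$ (with
$r\in R$), or $t+cv$ for $t$, we see that $\fq$ is an ideal.

Given $\fm$, there are $c\notin\fm$ and an automorphism $\theta$ of $\A^N$
over $R_c$ with $f=\theta(w,0)$. Since $\theta(0)=0$, the formula
$\theta_t(y)=\theta(ty)/t$ defines an automorphism over $R_c[t]$, and
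$f^{(t)}=\theta_t(w,0)$. The automorphism $\theta_{t+v}\circ\theta_t^{-1}$
takes $f^{(t)}$ to $f^{(t+v)}$. Both it and its inverse are congruent to the
identity modulo $v$, so both have coefficients in $R[t,v]$ once we substitute
$c^\nu v$ for $v$, with $\nu$ large. Thus $c^\nu\in\fq$. It follows that
$\fq=R$.

Taking $c=1$, $t=0$ and $v=1$, we find that $f$ is equivalent to its linear
part $f^{(0)}=\Lambda w$. The matrix $\Lambda$ has a left inverse, because
$w$ is a polynomial in $f$. Its cokernel is therefore projective, hence free,
and $\Lambda$ can be completed to an invertible matrix.
\end{proof}

Let $R$ be a finitely generated $k$-domain and let $f$ be a generating
$N$-tuple of $R[w_1,\dots,w_e]$, where $e\geq1$. To two distinct points $p,q$
in the same fibre of $\A^e_R\to\Spec R$ we attach their common image in
$\Spec R$ and the two directions $[w(p)-w(q)]$ and $[f(p)-f(q)]$. This
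defines a morphism
\begin{equation}\label{eq.secant}
(\A^e_R\times_R\A^e_R)\setminus\Delta\longrightarrow
\Spec R\times\PP^{e-1}\times\PP^{N-1}.
\end{equation}
Let $\Gamma$ be the closure of its image, and let $\Gamma_\fm$ be the fibre
of $\Gamma$ over a maximal ideal $\fm$ of $R$. Note that
$\dim\Gamma_\fm\geq e-1$. A tuple with entries in a discretely valued field
is called \emph{bounded} if all its entries lie in the valuation ring.

\begin{lem}\label{lem.secant}
If $\dim\Gamma_\fm\leq N-2$, then $f$ is rectifiable over $R_\fm$.
\end{lem}

\begin{proof}
We have $N>e$. For $0\leq i<e$, let $L_i\subset\PP^{e-1}\times\PP^{N-1}$ be
defined by the vanishing of the first $i$ coordinates on $\PP^{e-1}$ and the
last $N-i-1$ coordinates on $\PP^{N-1}$. It has codimension $N-1$. The group
$\GL_e\times\GL_N$ acts transitively on $\PP^{e-1}\times\PP^{N-1}$, and its
$k$-points are dense. So after general linear changes of $w$ and $f$,
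$\Gamma_\fm$ misses every $L_i$. By properness, $\Gamma$ misses every $L_i$
over all of $\Spec R_\fm$.

We claim that $h=(w_1,\dots,w_i,f_{i+2},\dots,f_N)$ is a closed embedding
over $R_\fm$. Two distinct geometric points in the same fibre of $h$ would
give a point of $\Gamma\cap L_i$. So would a nonzero tangent vector $v$
killed by $dh$, since $([v],[df(v)])$ is a limit of secant directions. Hence
$h$ is a monomorphism. To see that $h$ is proper, consider a discrete
valuation ring over $R_\fm$ and a point $p$ over its fraction field, with
$h(p)$ bounded and $w(p)$ unbounded. Then $f(p)$ is unbounded, because
$w\in R[f]$. The image of $(p,0)$ under \eqref{eq.secant} therefore
specializes to a point of $\Gamma\cap L_i$, which is impossible. This proves
the claim.

Thus $f_{i+1}$ is redundant in $(w_1,\dots,w_i,f_{i+1},\dots,f_N)$. By (R1)
we may replace $f_1,\dots,f_e$ by $w_1,\dots,w_e$, one at a time, and then
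replace the other entries by $0$.
\end{proof}

Taking $R=k$ gives Theorem~\ref{thm.classical}. The next lemma is the source
of redundant generators. For an extension of rings $B\subset A$, the
\emph{conductor} $\fc=\ann_B(A/B)$ is an ideal of both $A$ and $B$.

\begin{lem}\label{lem.split}
Let $B\subset A$ be rings such that the $B$-module $M=A/B$ is finitely
generated and locally cyclic, and let $\fc$ be the conductor. Suppose
$A=B[a,b,b']$, where $a\in A$ and $b,b'$ are tuples in $A$. Then there is
$\psi\in a+B$ such that every $\varphi\in\psi+\fc$ satisfies
\[
\varphi A\subset B[a,b']\qquad\text{and}\qquad(1-\varphi)A\subset B[a,b].
\]
\end{lem}

\begin{proof}
For every maximal ideal $\fn$ of $B$, the $B/\fn$-algebra $A/\fn A$ has
dimension at most $2$, so every subspace containing $1$ is a subalgebra. By
Nakayama's Lemma, the images of $a,b,b'$ generate $M$ as a $B$-module.

Let $N\subset M$ be the submodule generated by $a,b'$, and let $N'$ be the
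one generated by $a,b$. Put $\fa=\ann(M/N)$ and $\fa'=\ann(M/N')$. Since $M$
is locally cyclic, $N=\fa M$ and $N'=\fa'M$. Both ideals contain $\fc$, and
$N+N'=M$, so $\fa+\fa'=B$. The image of $a$ thus lies in
$\fa M\cap\fa'M=\fa\fa'M$. Choose $c\in\fa\fa'A$ with $a-c\in B$, and choose
$\varepsilon\in\fa$ with $1-\varepsilon\in\fa'$. Set $\psi=\varepsilon+c$.

If $\varphi\in\psi+\fc$, then $\varphi\in\fa A$ and $1-\varphi\in\fa'A$.
Finally, $\fa M=N$ implies that the ideal $\fa A$ is contained in $B[a,b']$,
and likewise $\fa'A\subset B[a,b]$.
\end{proof}

\begin{lem}\label{lem.family}
Let $n\geq4$ and $K\geq1$. There is a family of automorphisms
$\theta=(\theta_1,\dots,\theta_n)$ of $\A^n$, parametrized by a dense open
subset $\calA$ of an affine space, with the following property. Let
$\Sigma\subset\A^n_{\kbar}$ be a finite subscheme of length at most $4$, let
$\delta\colon\calO(\Sigma)\to\kbar^{\,\nu}$ be a linear surjection, and let
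$I\subset\{1,\dots,n\}$. Then the conditions
\begin{equation}\label{eq.conditions}
\delta(\theta_i|_\Sigma)=0\qquad\text{for all }i\in I
\end{equation}
define a subset of $\calA_{\kbar}$ of codimension at least
$\min\{K,\nu|I|\}$. Moreover, we may take $\calA=\GL_n\times\calA'$, where
$(\lambda,\theta')$ represents $\lambda\circ\theta'$.
\end{lem}

\begin{proof}
Let $\calA_1$ parametrize the composites $\sigma_n\cdots\sigma_1\lambda$,
where $\lambda\in\GL_n$ and $\sigma_i$ adds to the $i$-th coordinate a
polynomial of degree at most $3$ in the other coordinates. Consider the
restriction map $\calA_1\to\calO(\Sigma)^n$. For general $\lambda$, any three
coordinates of $\lambda$ generate the algebra $\calO(\Sigma)$, so polynomials
of degree at most $3$ in them span it. The restriction map is therefore
smooth at $(\mathrm{id},\dots,\mathrm{id},\lambda)$, and hence outside a
proper closed subset.

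Let $\calA=\GL_n\times\calA_1^K$ parametrize the composites
$\lambda\theta^{(K)}\cdots\theta^{(1)}$. Composition with an automorphism of
$\A^n$ is an automorphism of the variety $\calO(\Sigma)^n$. So
$\calA\to\calO(\Sigma)^n$ is smooth at a given point as soon as, for one
index $j$, the restriction map for the subscheme
$\theta^{(j-1)}\cdots\theta^{(1)}(\Sigma)$ is smooth at $\theta^{(j)}$.
Choosing $\theta^{(1)},\dots,\theta^{(K)}$ in turn, we see that the
non-smooth locus has codimension at least $K$. On the smooth locus,
\eqref{eq.conditions} is the preimage of a linear subspace of codimension
$\nu|I|$.
\end{proof}

We use Lemma~\ref{lem.family} through the usual incidence count. Suppose
$(\Sigma,\delta)$ varies in an algebraic family of dimension $D<K$. Then, for
generic $\theta$, the members satisfying \eqref{eq.conditions} form a set of
dimension at most $D-\nu|I|$. In particular, there are none if $D<\nu|I|$.

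\section{General Position}\label{sect.general}

Let $A$ be a polynomial algebra in $d$ variables over $k$, let $X=\Spec A$,
and let $f^0$ be a generating $n$-tuple of $A$, with $n\geq4$. Fix integers
$\rho,l\geq0$ with $e:=d-\rho-l\geq1$. We choose the following data
generically:
\begin{itemize}
\item an automorphism $\theta\in\calA$ as in Lemma~\ref{lem.family}, with
$K=4d+1$;
\item a basis $u_1,\dots,u_\rho,z_1,\dots,z_l,w_1,\dots,w_e$ of the linear
forms on $X$;
\item elements $Q_1,\dots,Q_l$ of the space $V$ of polynomials of degree at
most $2$ in $w=(w_1,\dots,w_e)$.
\end{itemize}
This means that we adjoin all their parameters to $k$ as independent
indeterminates, and call the resulting field $k$ again. Each of the three
choices is then generic over the field generated by the other two. No
generality is lost. Indeed, an automorphism rectifying $f^0$ over a purely
transcendental extension can be specialized to the original infinite field.
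Set
\[
f=\theta(f^0),\qquad x_i=z_i+Q_i(w),\qquad P=k[z,w]=k[x,w].
\]
Thus $(u,x,w)$ is a system of variables of $A$. Write
$\pi\colon X\to\Spec P$ for the projection, and $f_I=(f_i)_{i\in I}$.

\begin{lem}\label{lem.conductor}
Suppose $\rho\geq1$. Let $0\leq j\leq l$ and $I\subset\{1,\dots,n\}$ satisfy
\begin{equation}\label{eq.range}
|I|>d+\rho\qquad\text{and}\qquad 2(|I|+j)>3d+\rho.
\end{equation}
Put $B=k[x_1,\dots,x_j,f_I]$, and let $\fc$ be the conductor of
$B\subset A$. Then the $B$-module $A/B$ is finitely generated and locally
cyclic, and $A=\fc+P$.
\end{lem}

\begin{proof}
The last factor of $\theta$ is a generic linear map and $|I|\geq d$, so $A$
is finite over $k[f_I]$ by Noether normalization. Hence $A/B$ is finitely
generated. The remaining assertions may be checked over $\kbar$, so we extend
scalars to $\kbar$.

\emph{Step 1: subschemes of length two.} A function is constant on a length
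two subscheme $\Sigma\subset X$ if and only if it maps to zero in the line
$\calO(\Sigma)/\kbar$. We apply Lemma~\ref{lem.family}, with $\nu=1$, to the
subschemes $f^0(\Sigma)$.

The length two subschemes lying in fibres of $\pi$ form a family of dimension
$d+\rho<|I|$. So $f_I$ is constant on none of them.

All length two subschemes form a family of dimension $2d$. So the union of
those on which $f_I$ is constant has a closure $W$ of dimension at most
$2d-|I|<d-\rho$. The set $W$ depends only on $\theta$, and $\pi$ is a generic
linear projection to $\A^{d-\rho}$. Hence $\pi|_W$ is finite.

\emph{Step 2: the double point scheme.} Let $H=\Hilb^2(X/\A^j)$ be the
Hilbert scheme of length two subschemes of the fibres of $(x_1,\dots,x_j)$.
Let $\calU\to H$ be the universal family and $p\colon\calU\to X$ the
projection. The scheme $\calU$ is the blow-up of $X\times_{\A^j}X$ along the
diagonal, so $p$ is smooth of relative dimension $d-j$. Every element of $A$
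gives a section of the line bundle $\calO_\calU/\calO_H$ on $H$. Let
$Y\subset\calU$ be the preimage of the common zero scheme of the sections
given by $f_I$. We claim that
\begin{equation}\label{eq.mono}
\text{no length two subscheme of $Y$ lies in a fibre of $\pi\circ p$.}
\end{equation}

The map $\pi\circ p\colon\calU\to\A^{d-\rho}$ is smooth of relative dimension
$d-j+\rho$. So the length two subschemes $\tau\subset\calU$ lying in its
fibres form a family of dimension
\[
(d-\rho)+2(d-j+\rho)=3d+\rho-2j<2|I|.
\]
Suppose first that $\tau\to H$ factors through a reduced point $[\Sigma]$.
Then $\tau$ is the whole fibre of $\calU$ over $[\Sigma]$, so $\Sigma$ lies
in a fibre of $\pi$. By Step~1, $\tau\not\subset Y$.

Suppose now that $\tau\to H$ does not factor through a reduced point. Put
$S=\calO(\tau)$, and let $\Sigma_\tau\subset X\times\tau$ be the
corresponding family. It has length $4$, and $L=\calO(\Sigma_\tau)/S$ is a
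free $S$-module of rank one. We have $\tau\subset Y$ if and only if the linear
map $\delta_\tau\colon A\to L$ kills $f_I$.

The map $\delta_\tau$ is surjective. If it were not, its image would be a
line spanned by a generator of $L$. The kernel of $A\otimes S\to L$ would
then be $(\ker\delta_\tau)\otimes S$. Now the ideal of $\Sigma_\tau$ is the
largest ideal of $A\otimes S$ contained in this kernel, since $L$ is a
faithful $S$-module. That ideal would thus be extended from $A$, and the
family $\Sigma_\tau$ would be constant, contrary to assumption.

So $\delta_\tau$ is a surjection onto a two-dimensional space, and it factors
through a quotient algebra of $A$ of dimension at most $4$.
Lemma~\ref{lem.family}, with $\nu=2$, shows that no such $\tau$ lies in $Y$.
This proves \eqref{eq.mono}.

\emph{Step 3: the conductor.} Let $\Phi$ be a closed fibre of $X\to\Spec B$,
let $a\in\Phi$, and let $\fn\subset\calO(\Phi)$ be the ideal of $a$. The
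fibre of $Y\to X$ over $a$ parametrizes the length two subschemes of $\Phi$
containing $a$. It is therefore the scheme $\PP(\fn)$ of length one quotients
of the $\calO(\Phi)$-module $\fn$. If $\Phi$ had length at least $3$, then
$\fn$ would have a quotient $\fn'$ of length two. The subscheme
$\PP(\fn')\subset\PP(\fn)$ has length two if $\fn'$ is cyclic, and is a
projective line otherwise. Both cases contradict \eqref{eq.mono}. Hence every
$\Phi$ has length at most $2$, and $A/B$ is locally cyclic.

Put $C=B/\fc$ and $Z=\Spec A/\fc$. The $C$-module $A/B$ is faithful and
locally cyclic, hence invertible. The exact sequence
$0\to C\to A/\fc\to A/B\to0$ shows that $Z\to\Spec C$ is a flat family of
length two subschemes of $X$, on which $x_1,\dots,x_j$ and $f_I$ are
constant. It follows that the inclusion $Z\to X$ factors through
$p\colon Y\to X$, and that $Z\subset W$ as sets. By Step~1, $\pi|_Z$ is
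finite. By \eqref{eq.mono}, its closed fibres have length at most one. So
$\pi|_Z$ is a closed embedding, which means that $A=\fc+P$.
\end{proof}

The next lemma is the reason for the quadratic terms $Q_i$. For a subring
$R\subset\Frac A$, we write $RA$ for the subring generated by $R$ and $A$.

\begin{lem}\label{lem.infinity}
Let $J\subset\{1,\dots,n\}$ and $N=|J|$. Let $R\subset\Frac A$ be a finitely
generated $k$-algebra containing $x_1,\dots,x_l$. Suppose that $RA$ is a
polynomial algebra over $R$ in the variables $w$, and that $RA=R[f_J]$. Let
$\Gamma$ be the variety attached to the generating tuple $f_J$ by
\eqref{eq.secant}. Then for every maximal ideal $\fm$ of $R$,
\[
\dim\Gamma_\fm\leq\max\{d-1,\ 2d-2l\}.
\]
\end{lem}

\begin{proof}
Fix a $\kbar$-point of $\Spec R$ over $\fm$. Put $O=\kbar[[\varepsilon]]$ and
$F=\kbar((\varepsilon))$. Every $\kbar$-point $\gamma$ of $\Gamma$ over the
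fixed point is the limit of the image of an $F$-point $(p,q)$ of the source of
\eqref{eq.secant}. Here the induced homomorphism $R\to F$ takes values in $O$.
Since $A\subset RA$, we may view $p$ and $q$ as points of $X(F)$. They satisfy
\[
w(p)\neq w(q),\qquad f_J(p)\neq f_J(q),\qquad x_i(p)=x_i(q)\in O.
\]
We show that, in each of three cases, $\gamma$ lies in a fixed set of
dimension at most $\max\{d-1,2d-2l\}$.

\emph{Case 1: $w(p)$ and $w(q)$ are bounded.} The map \eqref{eq.secant}
extends to the blow-up of the diagonal, because the differences of the $w_i$
generate the ideal of the diagonal, and so do the differences of the entries
of $f_J$. Then $\gamma$ lies in the image of one fibre of this blow-up over
$\Spec R$. That fibre has dimension $2e\leq2d-2l$.

\emph{Case 2: exactly one of them, say $w(q)$, is bounded.} Then $f_J(q)$ is
bounded and $f_J(p)$ is not, so $\gamma$ is the limit of
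$([w(p)],[f_J(p)])$. Close up the graph of the rational map $([w],[f_J])$ on
$X$ in $\PP^d\times\PP^{e-1}\times\PP^{N-1}$. The point $\gamma$ lies in the
image of the part of this closure lying over the hyperplane at infinity of
$\PP^d$. That part has dimension at most $d-1$.

\emph{Case 3: both are unbounded.} Let $V_i=V\oplus kz_i$, and let $\Gr(V_i)$
be the Grassmannian of two-dimensional quotients of $V_i$. Evaluation at two
points of $X$ with different values of $w$ gives such a quotient. We thus
have a rational map
\[
X\times X\dashrightarrow\PP^{e-1}\times\PP^{N-1}\times\prod_{i=1}^l\Gr(V_i),
\]
whose first two components are the directions of the differences of $w$ and
of $f_J$. It is defined at $(p,q)$. The closure $\Gamma'$ of its image has
dimension at most $2d$ and does not depend on $Q_1,\dots,Q_l$.

For a point of $\Gamma'$, write $\eta_i$ for its quotient map on $V_i$. Let
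$\Gamma''\subset\Gamma'$ be the locus where $\eta_i(z_i+Q_i)=0$ for all $i$.
If $\eta_i$ is fixed and this equation has a solution $Q_i\in V$, then
$\eta_i(V)=\eta_i(V_i)$, so the solutions form an affine subspace of
codimension $2$. As the $Q_i$ are generic, $\dim\Gamma''\leq2d-2l$.

It remains to show that the limit in $\Gamma'$ of the image of $(p,q)$ lies
in $\Gamma''$. Let $\Lambda_i\subset F^2$ be the $O$-lattice spanned by the
vectors $(v(p),v(q))$, $v\in V_i$. The limiting quotient $\eta_i$ is the map
to $\Lambda_i/\varepsilon\Lambda_i$. Choose a linear form $\lambda$ in $w$
such that $\alpha=\lambda(p)$ and $\beta=\lambda(q)$ are both unbounded.
Since $\lambda,\lambda^2\in V$, we have
\[
(1,1)=(\alpha^{-1}+\beta^{-1})\,(\alpha,\beta)
-(\alpha\beta)^{-1}(\alpha^2,\beta^2)\in\varepsilon\Lambda_i.
\]
Hence $(x_i(p),x_i(q))=x_i(p)\cdot(1,1)\in\varepsilon\Lambda_i$, that is,
$\eta_i(z_i+Q_i)=0$.
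\end{proof}

\section{Proof of Theorem~\ref{thm.main}}\label{sect.proof}

We keep the notation of Section~\ref{sect.general}. It suffices to rectify
$f$. By Theorem~\ref{thm.classical}, we may assume that $n\leq2d+1$.

\subsection*{Part (a)}
Let $n=2d+1$ and $d\geq2$. Take $\rho=1$, $l=0$ and $I=\{2,\dots,n\}$.
Condition \eqref{eq.range} holds with $j=0$, so by Lemma~\ref{lem.conductor}
there is $\varphi\in u_1+P$ with $\varphi-f_1\in\fc\subset k[f_I]$. By (R1)
and (R2), it is enough to rectify $f_I$ over $R=k[\varphi]$. Here $e=d-1$ and
$N=2d$. The variety $\Gamma$ is irreducible, has dimension at most $2e+1$,
and dominates the line $\Spec R$. So $\dim\Gamma_\fm\leq2e=N-2$ for all
$\fm$. Lemmas~\ref{lem.secant} and~\ref{lem.patch} complete the proof of (a).

\subsection*{Part (b)}
The hypothesis gives $n\geq 4$ when $d=1$. So by part (a) we may assume that
$n\leq2d$, which forces $d\geq25$. We first find integers $\rho,s\geq1$ such
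that
\begin{align}
2n&>3d+3\rho+4s,\label{eq.a}\\
n&>d+\rho(s+2)+s,\label{eq.b}\\
n+\rho(s-1)&\geq2d+2.\label{eq.c}
\end{align}
Put $\mu=2d+2-n$ and $\sigma=2n-3d$. Then $\sigma\geq5\sqrt d$ and
$2\mu=d+4-\sigma$, so
\[
48\mu\leq24d+96-120\sqrt d\leq(5\sqrt d-11)^2.
\]
Let $t=\lceil\sqrt{3\mu}/2\rceil$, $s=t+1$ and $\rho=\lceil\mu/t\rceil$. Then
\eqref{eq.c} is clear. Next,
\[
3\rho+4s<3\mu/t+4t+7<4\sqrt{3\mu}+11\leq5\sqrt d\leq\sigma,
\]
which is \eqref{eq.a}. Finally, $\rho t\leq\mu+s-2$, so
\[
\rho(s+2)+s\leq\mu+3\rho+2s-2<\mu+\sigma-2=n-d,
\]
which is \eqref{eq.b}.

Make the choices of Section~\ref{sect.general} with this $\rho$ and with
$l=\rho s$. By \eqref{eq.b} and $n\leq2d$, we have $e=d-\rho(s+1)\geq1$.

For $0\leq r\leq\rho$, define a \emph{stage of level $r$} to be a pair
$(R,J)$, where $R\subset\Frac A$ is a Laurent ring and
$J\subset\{1,\dots,n\}$ has $n-r(s+1)$ elements, such that:
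\begin{enumerate}
\item[(1)] $R$ contains $x_1,\dots,x_{rs}$;
\item[(2)] $RA$ is a polynomial algebra over $R$ in the variables
\[
u_{r+1},\dots,u_\rho,\quad x_{rs+1},\dots,x_l,\quad w_1,\dots,w_e;
\]
\item[(3)] $RA=R[f_J]$.
\end{enumerate}
We claim that for every stage $(R,J)$, the tuple $f_J$ is rectifiable over
$R$. The pair $(k,\{1,\dots,n\})$ is a stage of level $0$, so the claim
implies the theorem. We prove the claim by descending induction on $r$.

Let $r=\rho$ and $N=|J|=n-\rho(s+1)$. We have $d-1\leq N-2$ by \eqref{eq.b},
and $2d-2l\leq N-2$ by \eqref{eq.c}. Lemma~\ref{lem.infinity} gives
$\dim\Gamma_\fm\leq N-2$ for all $\fm$. So $f_J$ is rectifiable by
Lemmas~\ref{lem.secant} and~\ref{lem.patch}.

Now let $r<\rho$, and assume the claim for level $r+1$. Choose a partition
\[
J=\{i\}\sqcup S\sqcup S'\sqcup I,\qquad|S|=|S'|=s,
\]
and put $j=rs$. By \eqref{eq.b} and \eqref{eq.a},
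\begin{align*}
|I|&=n-r(s+1)-2s-1\geq n-\rho(s+1)-s>d+\rho,\\
2(|I|+j)&=2(n-r-2s-1)\geq2(n-\rho-2s)>3d+\rho.
\end{align*}
So Lemma~\ref{lem.conductor} applies to $B=k[x_1,\dots,x_j,f_I]$, whose
conductor we denote by $\fc$.

Put $A'=RA$ and $B'=R[f_I]$. By (1), $B\subset B'$. The $B'$-module $A'/B'$
is a quotient of $B'\otimes_B(A/B)$. It is therefore finitely generated and
locally cyclic, and its annihilator $\fc'$ contains $\fc$. From $A=\fc+P$ we
obtain
\begin{equation}\label{eq.sum}
A'=\fc'+R[x_{j+1},\dots,x_l,w].
\end{equation}
By (3), $A'=B'[f_i,f_S,f_{S'}]$. Let $\psi\in f_i+B'$ be the element given by
Lemma~\ref{lem.split}. Applying \eqref{eq.sum} to $u_{r+1}-\psi$, we find
$\varphi\in\psi+\fc'$ with
\[
\varphi\in u_{r+1}+R[x_{j+1},\dots,x_l,w].
\]
Thus $\varphi$ can take the place of $u_{r+1}$ in the system of variables
(2). Moreover, $\varphi-f_i\in B'$, so Lemma~\ref{lem.split} gives
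\begin{equation}\label{eq.redundant}
\varphi A'\subset R[\varphi,f_I,f_{S'}],\qquad
(1-\varphi)A'\subset R[\varphi,f_I,f_S].
\end{equation}

By (R1) and (R2), it is enough to rectify $(f_S,f_{S'},f_I)$ over the Laurent
ring $R[\varphi]$. By Lemma~\ref{lem.patch}, it is enough to do so over
$R[\varphi,\varphi^{-1}]$ and over $R[\varphi,(1-\varphi)^{-1}]$.

Over $R[\varphi,\varphi^{-1}]$, the entries $f_S$ are redundant by
\eqref{eq.redundant}. Replace them by $x_{j+1},\dots,x_{j+s}$. By (R2), it
remains to rectify $f_{I\cup S'}$ over
\[
\widetilde R=R[\varphi,\varphi^{-1},x_{j+1},\dots,x_{j+s}].
\]
We have $\widetilde RA=A'[\varphi^{-1}]$, and $(\widetilde R,I\cup S')$ is a
stage of level $r+1$. So the induction hypothesis applies. The argument over
$R[\varphi,(1-\varphi)^{-1}]$ is the same, with $1-\varphi$ in place of
$\varphi$ and with $S$ and $S'$ interchanged. This proves the claim, and with
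it Theorem~\ref{thm.main}.\qed

\section{Applications}\label{sect.applications}

\begin{cor}
Suppose $(d,n)$ satisfies condition (a) or (b) of Theorem~\ref{thm.main}.
Then
\begin{enumerate}
\item[(a)] the automorphism group of $\A^n_k$ acts transitively on the closed
embeddings $\A^d_k\to\A^n_k$;
\item[(b)] every isomorphism between closed subvarieties of $\A^n_k$ that are
isomorphic to $\A^d_k$ extends to an automorphism of $\A^n_k$;
\item[(c)] the kernel of any surjection of $k$-algebras
$k[y_1,\dots,y_n]\to k[w_1,\dots,w_d]$ is generated by $n-d$ members of a
system of variables.
\end{enumerate}
\end{cor}

\begin{proof}
Part (a) is Theorem~\ref{thm.main}, and (b) restates (a). Part (c) holds for
the tuple $(w,0)$ and is preserved under equivalence.
\end{proof}

A generating $N$-tuple of $k[w_1,\dots,w_d]$ becomes rectifiable when $d$
zeros are appended to it, by (R1). Theorem~\ref{thm.classical} shows that
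$2d+2-N$ zeros also suffice. Our last result halves the latter number.

\begin{prp}\label{prp.stable}
Let $f$ be a generating $N$-tuple of $k[w_1,\dots,w_d]$, where $N>d$. If
$n\geq N$ and $2n\geq2d+N+2$, then the $n$-tuple $(f,0,\dots,0)$ is
rectifiable.
\end{prp}

\begin{proof}
Put $l=n-N$. We may assume that $l<d$. Choose variables $(x,w)$ as in
Section~\ref{sect.general}, with $\rho=0$. We take $\theta=\mathrm{id}$, since
the proof of Lemma~\ref{lem.infinity} uses only the genericity of the $Q_i$.
Replace the $l$ zeros by $x_1,\dots,x_l$. By (R2), it suffices to rectify $f$
over $k[x_1,\dots,x_l]$. The hypotheses give $\max\{d-1,2d-2l\}\leq N-2$, so
Lemmas~\ref{lem.infinity}, \ref{lem.secant} and~\ref{lem.patch} apply.
\end{proof}

For example, every closed embedding $\A^d\to\A^{d+1}$ becomes rectifiable in
$\A^n$ when $2n\geq3d+3$, in any characteristic. Every closed embedding
$\A^d\to\A^{d+2}$ becomes rectifiable throughout Haefliger's range
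$2n>3d+3$.

\begin{remark}
For $n\leq2d$, the proof of Theorem~\ref{thm.main}(b) uses only the existence
of $\rho,s\geq1$ satisfying \eqref{eq.a}--\eqref{eq.c}. This gives slightly
more than the stated bound. For instance, the choice $\rho=s=2$ shows that
every closed embedding $\A^d\to\A^{2d}$ is rectifiable when $d\geq15$.
\end{remark}

\end{document}
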